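\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Zz}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Rct}{Rct}
\newcommand{\glct}{\mathrm{glct}}
\newcommand{\lct}{\mathrm{lct}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On explicit gaps and volume bounds in every dimension}
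\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14J45, 14C20, 14B05}

\begin{abstract}
We bound the gaps of log canonical thresholds and the volumes of log pairs explicitly, in every dimension and for every hyperstandard set $\Phi_p$. The $1$-gap of global lc thresholds in dimension $d$ lies between $(16p)^{-2^d}$ and $p^{-2^d}$. An lc pair of general type of dimension $n$ has volume at least $(16p)^{-n2^{n+1}}$. In both bounds only the absolute constant $16$ can be improved. The key input is a sharp inequality between the volume of a pair and the degrees of $n+1$ algebraically independent pluricanonical forms. It is an equality for Koll\'ar's conjecturally extremal pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\Cc$.

By the theorems of Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX13,HMX14}, once the dimension and a DCC set of coefficients are fixed, local and global lc thresholds cannot approach $1$ from below, and volumes of pairs of general type cannot approach $0$. The proofs do not give numbers. For surfaces, explicit bounds are due to Koll\'ar \cite{Kol94} and Alexeev--Mori \cite{AM04}, and He--Shokurov \cite{HS26} recently gave an algorithm for the exact gaps. Birkar and Liu \cite{BL23} obtained the first explicit bounds for threefolds. They also introduced the gaps $\delta_{\lct}(d,p)$ and $\delta_{\glct}(d,p)$ attached to the sets
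$$\Phi_p=\Big\{1-\frac{k}{pe}\ \Big|\ e\in\Zz_{>0},\ k\in\Zz,\ 0\le k\le p\Big\},$$
and named two obstacles to extending their approach: the gap of minimal log discrepancies in dimension $\geq4$, and effective finiteness of B-representations. In arbitrary dimension, Bie, Du and Yu \cite{BDY26} found the optimal power of $\epsilon$ in the volume bound for $\epsilon$-lc Fano varieties, with constants that come from the BAB theorem.

Here we bound these gaps for all $d$ and $p$ by a method that meets neither obstacle. Throughout, we put
$$\bar p:=\max\{p,2\},\qquad q_0:=\bar p,\qquad q_{i+1}:=q_i(q_i+1).$$
For $p=1$ this is the sequence $2,6,42,1806,\dots$ of Sylvester numbers minus one.

\medskip
\noindent\textbf{Explicit gaps of lc thresholds}. Our first theorem determines the gaps up to an absolute constant in the base.

\begin{thm}\label{thm:gap}
For all positive integers $d$ and $p$,
$$\frac1{(16p)^{2^d}}\ \le\ \delta_{\glct}(d,p)=\delta_{\lct}(d+1,p)\ \le\ \frac1{q_d}\ \le\ \frac1{\bar p^{\,2^d}}.$$
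\end{thm}

The new statement is the first inequality. The equality is \cite[Lemma 3.7]{BL23}, and the upper bound comes from well-known examples. For comparison, the lower bound for $\delta_{\glct}(2,p)$ in \cite[Section 8]{BL23} is the reciprocal of a tower of seventeen exponentials in $p$.

\medskip
\noindent\textbf{Explicit bounds for exceptional and Calabi--Yau pairs}. By the comparison results of \cite[Section 3]{BL23}, the same number bounds several other invariants.

\begin{cor}\label{cor:mld}
Let $(X,B)$ be a projective lc pair of dimension $d$ with $B\in\Phi_p$, and let $\gamma:=(16p)^{-2^d}$.
\begin{enumerate}
\item If $X$ is of Fano type, $(X,B)$ is $\Rr$-complementary, and $S\neq 0$ is an effective $\Qq$-Cartier Weil divisor, then $\Rct(X,B;S)\notin(1-\gamma,1)$.
\item If $X$ is of Fano type and $(X,B)$ is exceptional, then $(X,B)$ is $\gamma$-lc.
\item If $(X,B)$ is klt and $K_X+B\equiv0$, then $(X,B)$ is $\gamma$-lc.
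\end{enumerate}
\end{cor}

For threefolds with standard coefficients we have $\gamma^{-1}=2^{32}$. The corresponding constant in \cite{BL23} is $2\cdot84^{256\cdot42^5+338}$.

\medskip
\noindent\textbf{Explicit bounds for volumes}. We deduce Theorem \ref{thm:gap} from a bound for pairs of general type. For a nef divisor $A$, we write $\varepsilon(A)$ for its Seshadri constant at a very general point.

\begin{thm}\label{thm:vol}
Let $(Z,B)$ be a projective lc pair of dimension $n\geq1$ such that $B\in\Phi_p$ and $K_Z+B$ is big. Then
$$\vol(K_Z+B)\ge(16p)^{-n2^{n+1}}.$$
If $K_Z+B$ is also nef, then $\varepsilon(K_Z+B)\ge26(n+2)(16p)^{-2^{n+1}}$.
\end{thm}

There are such pairs of volume $q_{n+1}^{-n}\le p^{-n2^{n+1}}$. Applying the theorem to quotients as in \cite{HMX13}, we see that an $n$-fold $Y$ of general type has at most $2^{n2^{n+3}}\vol(Y)$ birational automorphisms.

\medskip
\noindent\textbf{A sharp bound from pluricanonical forms}. Algebraically independent pluricanonical forms of different degrees give rational functions only after they are raised to a common degree, which may be as large as the product of their degrees. The next theorem replaces the product by the sum.

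\begin{thm}\label{thm:jac}
Let $(Z,B)$ be a projective lc pair of dimension $n\geq 1$ with $B\in\Phi_p$. Let $d_0,\dots,d_n$ be positive multiples of $p$, and let $\sigma_i\in H^0(Z,\lfloor d_i(K_Z+B)\rfloor)$ be algebraically independent elements of the log canonical ring. Put
$$N:=\bar p\,(1+d_0+\dots+d_n).$$
Then $|\lfloor N(K_Z+B)\rfloor|$ defines a generically finite map. In particular, $\vol(K_Z+B)\ge N^{-n}$. For every $n$ and $p$ there is a pair for which equality holds with $N=q_{n+1}$.
\end{thm}

For $p=1$, the values $q_d^{-1}$ and $q_{n+1}^{-n}$ are conjectured to be the true minima (see \cite{Kol94}, \cite[Section 8]{Kol97}, \cite{ETW22}). \emph{We do not prove these conjectures.} Our lower bounds exceed the cubes of the conjectured values for $d\ge2$ and $n\geq1$.

\medskip
\noindent\textit{Structure of the proof}. Suppose that $K_Z+B$ is nef and big and that $\varepsilon(K_Z+B)\approx 1/D$ with $D$ very large. We pass to a compactified cone $X$ over $Z$, whose regular functions are the pluricanonical forms. The forms of degree at most $D$ polarize $X$ with volume at least about $D/p$. So a small Seshadri constant on $Z$ gives a \emph{large} volume on $X$.

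We then cut down lc centers on $X$ in the manner of \cite{AS95,HMX14}. The main point is that $X$ carries a pluricanonical volume form. Because of this, the degree of a $j$-dimensional center is controlled by the minimal volume in dimension $j-1$, rather than $j$. This lets the induction close, and it produces the exponent $2^n$. The outcome is that $X$ has a large Seshadri constant, so it has $n+1$ algebraically independent functions of small degree. Theorem \ref{thm:jac} then shows that $\varepsilon(K_Z+B)$ is larger than we assumed.

Theorem \ref{thm:jac} is proved by realizing a logarithmic Gauss map \cite{Kap91} inside $|\lfloor N(K_Z+B)\rfloor|$. Its role, to exclude an approximate torus action, is suggested by Xiao's linear bound for abelian automorphism groups \cite{Xia96}.

\medskip
\noindent\textit{Structure of the paper}. Section \ref{sec:pre} collects the tools. Theorem \ref{thm:jac} is proved in Section \ref{sec:jac}. Section \ref{sec:cone} bounds the degrees of lc centers on the cone, and Section \ref{sec:ses} bounds its Seshadri constant. The remaining theorems are proved in Section \ref{sec:main}, and Section \ref{sec:ex} contains the examples.

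\section{Preliminaries}\label{sec:pre}

Our terminology is that of \cite{KM98,Laz04}. For exceptional pairs and $\Rr$-complementary thresholds we follow \cite{BL23}.

\subsection{Sets and gaps}
We write $B\in\Phi_p$ if all coefficients of $B$ lie in $\Phi_p$. Every nonzero element of $\Phi_p$ is at least $1/\bar p$. If $(Y,\Gamma)$ is lc, $\Gamma\in\Phi_p$, and $E$ is a component of $\lfloor\Gamma\rfloor$, then the different on the normalization of $E$ again belongs to $\Phi_p$. This follows from the usual formula for the different and \cite[Lemma 2.2]{BL23}.

\begin{defn}[{\cite[Definition 3.2]{BL23}}]
Let $S$ range over nonzero effective Weil divisors on varieties $X$ of dimension $d$, and let $B\in\Phi_p$. Then $\delta_{\lct}(d,p)$ is the infimum of $1-t$ over all thresholds $t=\lct(X,B;S)<1$. Similarly, $\delta_{\glct}(d,p)$ is the infimum of $1-t$ over all $t<1$ such that $(X,B+tS)$ is projective and lc with $K_X+B+tS\equiv0$.
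\end{defn}

We denote by $v_j$ the infimum of $\vol(K_Y+\Gamma)$ over projective lc pairs of dimension $j$ with $\Gamma\in\Phi_p$ and $K_Y+\Gamma$ big. We set $v_0:=1$.

\subsection{Very general points and Seshadri constants}\label{sub:vg}
A \emph{very general} point is one outside a countable union of proper closed subsets, which may depend on all data fixed before the point is chosen.

Let $G$ be a projective variety and $z\in G$ a very general point. Stratifying the Hilbert scheme and using generic smoothness, we get the following. Every subvariety $F\ni z$ is the birational image of a fiber $W$ of a smooth projective family $\mathcal W\to T$, with $T$ smooth, under a morphism $g\colon\mathcal W\to G$ which is smooth at all points over $z$. After cutting $T$ by general hypersurfaces through the given point, we may instead assume that $g$ is \'etale at the generic point of $W$.

For a nef $\Qq$-divisor $A$ on $G$ we have $\varepsilon(A)=\inf_V A\cdot V/\mult_zV$, where $V$ runs over the curves through $z$. We will use three standard facts (cf.\ \cite{EKL95}, \cite[Chapter 5]{Laz04}). First, $A^j\cdot F\ge\varepsilon(A)^j$ for each $j$-dimensional subvariety $F\ni z$. Second, if $G$ is normal and $|\lfloor NA\rfloor|$ is generically finite, then $\varepsilon(A)\ge1/N$. The third follows from Kawamata--Viehweg vanishing on the blow-up of a resolution at $z$:

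\begin{lem}\label{lem:jets}
Let $X$ be a normal projective variety, $M$ a Weil divisor, and $\Delta\ge0$ a $\Qq$-divisor. Assume that $A:=M-K_X-\Delta$ is $\Qq$-Cartier, nef and big, and that $\varepsilon(A)>\dim X+1$. Then $H^0(X,M)$ separates $1$-jets at a general point.
\end{lem}

\begin{lem}\label{lem:curve}
Let $z$ be a very general point of a projective variety $G$. Let $V\ni z$ be a curve and $D\ge0$ a $\Qq$-Cartier $\Qq$-divisor, both allowed to depend on $z$. If $(G,D)$ is not klt at $z$ but is klt at the generic point of $V$, then $D\cdot V\ge\mult_zV$.
\end{lem}
\begin{proof}
Take $f\colon\mathcal W\to T$ and $g$ as above, with fiber $C$ normalizing $V$ and $g$ smooth over $z$. Let $Q$ be the divisor on $C$ defined by $\mathfrak m_z\mathcal O_C$. Its degree is $\mult_zV$. Let $\mathcal J$ be the multiplier ideal of $g^*D$. Multiplier ideals commute with smooth pullback, so $0\ne\mathcal J\mathcal O_C\subset\mathcal O_C(-Q)$.

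After an \'etale base change, $\mathcal O_C(Q)$ extends to a line bundle $\mathcal N$ on $\mathcal W$. If $D\cdot V<\deg Q$, then $R^1f_*(\omega_{\mathcal W}\otimes\mathcal N\otimes\mathcal J)=0$ by Nadel vanishing. The fibers of $f$ are curves, so the quotient $\omega_C(Q)\otimes\mathcal J\mathcal O_C$ has no $H^1$. This is impossible for a nonzero subsheaf of $\omega_C$.
\end{proof}

\subsection{Cutting lc centers}
In this subsection $X$ is a $\Qq$-factorial klt projective variety and $H$ is a semi-ample and big $\Qq$-divisor. All subvarieties contain a very general point of $X$. We write $\deg G:=H^{\dim G}\cdot G$.

\begin{defn}
A subvariety $G\subsetneq X$ is \emph{cut out at cost $c$} if there is $0\le\Theta\sim_\Qq c'H$ with $c'\le c$ such that, over a neighborhood of the generic point of $G$, the pair $(X,\Theta)$ is lc and has exactly one lc place, whose center is $G$. By convention, $X$ is cut out at cost $0$.
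\end{defn}

\begin{lem}\label{lem:count}
Let $G\subset X$ have dimension $g$, and let $F\subsetneq G$ be a subvariety of dimension $j\geq 0$ through a very general point of $G$. Put $r:=g-j$. For every rational number
$$c'>r\left(\binom gj\frac{\deg F}{\deg G}\right)^{1/r}$$
there is $0\le D\sim_\Qq c'H$, not containing $G$, such that $(G,D|_G)$ is not klt along $F$.
\end{lem}
\begin{proof}
Take $W\subset\mathcal W\to G$ as in Subsection \ref{sub:vg}, \'etale at the generic point of $W$. The normal bundle of $W$ is trivial of rank $r$. Hence vanishing to order $s$ at the generic point of $F$ is ensured by at most $\binom{s+r-1}{r}h^0(W,kH)$ linear conditions on sections of $kH$. For $s=rk/c'$ and $k$ large and divisible, this number is asymptotic to
$$\frac{(r/c')^r\deg F}{r!\,j!}\,k^g<\frac{\deg G}{g!}\,k^g.$$
The right side is asymptotic to the rank of the restriction of $H^0(X,kH)$ to $G$. So we can find $D$ with $\mult_F(D|_G)\ge r$.
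\end{proof}

\begin{lem}\label{lem:cut}
Assume that $G$ is cut out at cost $c$. Then there is a smooth dense open subset $G^\circ\subset G$ with the following property. Let $0\le D\sim_\Qq c'H$ be a divisor not containing $G$, and let $G'$ be the closure of an lc center of $(G^\circ,D|_{G^\circ})$. Then $G'$ is cut out at cost $c+c'+\eta$ for every $\eta>0$.
\end{lem}
\begin{proof}
By tie breaking \cite[Proposition 8.7.1]{Kol07}, it is enough to show that $G'$ is an lc center of $(X,\Theta+D)$. We may assume $G\ne X$. Take a log resolution $f\colon Y\to X$ and write $K_Y+S+R=f^*(K_X+\Theta)$, where $S$ is the lc place. Shrink $X$ around the generic point of $G$ so that $G$ is smooth, the coefficients of $R$ are less than $1$, and $(S,\Supp R|_S)$ is log smooth over $G$. This defines $G^\circ$.

Let $D'\ge0$ be any $\Qq$-divisor not containing $G$, and let $z\in G^\circ$. If $(X,\Theta+D')$ is lc at $z$, restriction to $S$ shows that $(G,D'|_G)$ is lc at $z$. Conversely, suppose that $(G,D'|_G)$ is klt at $z$. Then $(S,(R^{>0}+f^*D')|_S)$ is klt over $z$. By inversion of adjunction and the connectedness theorem \cite[Theorems 5.50 and 5.48]{KM98}, $(X,\Theta+D')$ is lc at $z$. Passing to a limit, we see that $(X,\Theta+D')$ is lc at $z$ if and only if $(G,D'|_G)$ is.

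Apply this to $D$ and to $D+tA$ for $0<t\ll1$, where $A$ is a general sufficiently ample divisor containing $G'$. It shows that $G'$ is an lc center of $(X,\Theta+D)$.
\end{proof}

\section{Jacobians of pluricanonical forms}\label{sec:jac}

The aim of this section is Theorem \ref{thm:jac}. Its sharpness is checked in Example \ref{ex:vol}.

Let $K:=\Cc(Z)$ and fix a rational $n$-form $\omega\ne0$. We identify a rational $d$-canonical form $\sigma=f\omega^d$ with the element $fu^d$ of $K(u)$, where $u$ is a variable. Then $\dlog\sigma=\dlog f+d\dlog u$. For nonzero $\sigma_i=f_i\omega^{d_i}$ we have
\begin{equation}\label{eq:psi}
\bigwedge_{i=0}^n\dlog\sigma_i=\dlog u\wedge\psi,\qquad
\psi=\psi(\sigma_0,\dots,\sigma_n):=\sum_{i=0}^n(-1)^id_i\bigwedge_{l\ne i}\dlog f_l.
\end{equation}
The $n$-form $\psi$ does not depend on $\omega$. It is nonzero exactly when the $\sigma_i$ are algebraically independent.

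\begin{lem}\label{lem:psi}
Let $E$ be a prime divisor on $Z$. Then $\ord_E\psi\ge-1$. If $\ord_E\sigma_i=-bd_i$ for some $b\in\Qq$ and all $i$, then $\ord_E\psi\ge0$.
\end{lem}
\begin{proof}
A wedge product of forms $\dlog f$ has at most a simple pole. For the second claim, choose $\omega$ with $\ord_E\omega=0$, and write $f_i=x^{-bd_i}h_i$, where $x$ is a local equation of $E$ and the $h_i$ are units. Then $\dlog\sigma_i=\dlog h_i+d_i(\dlog u-b\dlog x)$. There are no nonzero $(n+1)$-forms on $Z$, so \eqref{eq:psi} holds with $h_l$ in place of $f_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jac}]
Let $\psi:=\psi(\sigma_0,\dots,\sigma_n)\neq0$ and $J:=\psi\sigma_0\cdots\sigma_n$. Then $J$ has degree $r:=1+\sum d_i$, and $N=\bar pr$. Write
\begin{equation}\label{eq:ci}
\dlog J=\sum_{i=0}^nc_i\dlog\sigma_i.
\end{equation}
By Cramer's rule, $c_i=\psi_i/\psi\in K$, where $\psi_i$ is the form \eqref{eq:psi} with $\sigma_i$ replaced by $J$.

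\medskip
\noindent\textbf{Step 1}. We show that $J^{\bar p}$ and all $c_iJ^{\bar p}$ are sections of $\lfloor N(K_Z+B)\rfloor$.

Let $E$ be a prime divisor with coefficient $b=1-\frac k{pe}$ in $B$. As $p\mid d_i$, the numbers $a_i:=\ord_E\sigma_i+d_ib$ lie in $\frac1e\Zz_{\ge0}$. Put
$$a:=\sum a_i,\qquad o:=\ord_E\psi+1\geq 0,\qquad \alpha:=\ord_EJ+rb=o-1+b+a.$$
We need $\alpha\ge0$ and $\ord_Ec_i+\bar p\alpha\ge0$. By Lemma \ref{lem:psi} we have $\ord_Ec_i\ge-o$, so both hold as soon as $\bar p\alpha\ge o$.

If $o=0$, then $a>0$ by Lemma \ref{lem:psi}. Hence $a\ge\frac1e\ge1-b$, and $\alpha\ge0$. If $o\ge2$, then $\bar p\alpha\ge2(o-1)\ge o$. Suppose that $o=1$, so that $\alpha=a+b$. If $b>0$, then $\bar p\alpha\ge\bar pb\ge1$. If $b=0$, then $a$ is an integer, so we are done unless $a=0$. In that last case $J$ and all $\sigma_i$ have order zero along $E$. Lemma \ref{lem:psi} then shows that $\psi_i$, and hence $c_i$, is regular along $E$.

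\medskip
\noindent\textbf{Step 2}. We identify $(c_0,\dots,c_n)$ with a logarithmic Gauss map.

Take $\omega=\psi$, and put $z_i:=\sigma_i/\psi^{d_i}\in K$. By \eqref{eq:psi}, $\psi$ is the pullback of a translation invariant $n$-form $\psi'$ under
$$z=(z_0,\dots,z_n)\colon Z\dashrightarrow\mathbb G_m^{n+1}.$$
Since $\psi\ne0$, the map $z$ is generically finite onto a hypersurface $Z'$. Put $y_i:=c_i-1$. Equation \eqref{eq:ci} becomes
$$\sum y_id_i=1,\qquad\sum y_i\dlog z_i=0.$$
Thus the nonzero vector $(y_i)$ spans the conormal space of $Z'$ at the generic point.

\medskip
\noindent\textbf{Step 3}. We show that $\Cc(y_0,\dots,y_n)$ has transcendence degree $n$. By Step 1, this proves the theorem.

Otherwise the $y_i$ lie in a subfield $K_1\subset K$ of transcendence degree $n-1$. Some $z_i$ is transcendental over $K_1$, so the function field in one variable $K/K_1$ has a place $v$ with $\nu:=(v(z_i))_i\ne0$. Taking the residue of $\sum y_i\dlog z_i=0$ in $\Omega_{K/K_1}$ at $v$ gives $\sum y_i\nu_i=0$. We may divide $\nu$ by the greatest common divisor of its entries. By Step 2, the vector field $\sum\nu_iz_i\partial_{z_i}$ is tangent to $Z'$. So $Z'$ is invariant under the one-parameter subgroup $\nu$, and $Z'\cong\mathbb G_m\times Z''$.

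Let $s$ be the coordinate on $\mathbb G_m$. Then $\psi'|_{Z'}=\dlog s\wedge\psi''$ for a form $\psi''$ on $Z''$, and $z_i/s^{\nu_i}$ is a function on $Z''$. Choose $i$ with $\nu_i\ne0$. The form $z_i\psi'^{d_i}$ has a pole of order greater than $d_i$ along $s=0$ or $s=\infty$. By the ramification formula, its pullback $\sigma_i$ has a pole of order greater than $d_i$ along some divisor over $Z$. This is impossible, because $\sigma_i$ is a section of $\lfloor d_i(K_Z+B)\rfloor$ and $(Z,B)$ is lc.
\end{proof}

\section{Lc centers on the canonical cone}\label{sec:cone}

\subsection{The cone}

\begin{setup}\label{setup}
Let $(Z,B)$ be a $\Qq$-factorial projective klt pair of dimension $n\geq 1$ such that $B\in\Phi_p$ and $K_Z+B$ is nef and big, hence semi-ample. Fix $K_Z=\Div\omega$, and put $L:=p(K_Z+B)$ and $m:=n+1$.

Choose $r$ such that $rL$ is Cartier. Let $X$ be the normalization of the bundle $\mathbb P(\mathcal O\oplus\mathcal O(rL))$ in the field $\Cc(Z)(t)$, where $t^r$ is the fiber coordinate. The projection $\pi\colon X\to Z$ has two disjoint sections $X_0$ and $X_\infty$, and
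$$\Div t=X_0-X_\infty+\pi^*L.$$
The divisor $X_\infty$ is semi-ample and big, $X_\infty|_{X_\infty}\sim_\Qq L$, and
\begin{equation}\label{eq:sections}
H^0(X,kX_\infty)=\bigoplus_{i=0}^kH^0(Z,\lfloor iL\rfloor)\,t^i.
\end{equation}
The class group of $X$ is generated by $X_\infty$ and the preimages of prime divisors of $Z$, so $X$ is $\Qq$-factorial.

Let $E\subset Z$ be a prime divisor with coefficient $b$ in $B$, and let $e$ be the denominator of $pb$. Then $\pi^*E=e\tilde E$ for a prime divisor $\tilde E$, and $e(1-b)\le1$ because $b\in\Phi_p$. Put
$$K_X:=\Div(\dlog t\wedge\omega),\qquad\Delta:=\sum_E(1-e(1-b))\tilde E\ge0.$$
Then
$$K_X+\Delta+X_0+X_\infty=\pi^*(K_Z+B).$$
The pair $(X,\Delta+X_0+X_\infty)$ is a finite crepant cover of a plt pair, so it is plt. Finally, put
$$\Lambda_X:=\Delta+\Big(1-\frac1p\Big)X_\infty+\Big(1+\frac1p\Big)X_0\ge0,\qquad\text{so that}\qquad p(K_X+\Lambda_X)=\Div t.$$
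We fix a rational number $\delta>0$ and define the polarization $H$ by $\delta H=\frac1pX_\infty$.
\end{setup}

The goal of this section is the following estimate.

\begin{prop}\label{prop:degree}
In Set-up \ref{setup}, let $G\subsetneq X$ be a subvariety of dimension $j\ge1$ through a very general point. Assume that $G$ is cut out at cost $c$ and that $\pi|_G$ is generically finite. Then
$$(2c+\delta)^j\deg G\ge\frac{v_{j-1}}p.$$
\end{prop}

\subsection{Pairs with a volume form}

\begin{lem}\label{lem:form}
Let $W$ be a smooth projective variety of dimension $j\ge1$. Let $\Lambda=\sum(1-a_E)E$ be a $\Qq$-divisor such that $K_W+\Lambda\sim_\Qq0$ and $p\Lambda$ is integral. Let $S$ be a reduced divisor such that $S\cup\Supp\Lambda$ is snc and $0<a_E\le1$ for all $E\not\subset S$. Put
$$\Gamma:=S+\sum_{E\not\subset S}(1-a_E)E,\qquad P:=\sum_{E\subset S,\ a_E>0}a_EE.$$
If $K_W+\Gamma$ is big, then $\vol(P)\ge v_{j-1}/p$.
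\end{lem}
\begin{proof}
We have $K_W+\Gamma\sim_\Qq\sum_{E\subset S}a_EE\le P$, so $P\ne0$. This settles the case $j=1$. Assume $j\ge2$.

Lower the coefficient in $\Gamma$ of each $E$ with $a_E\le0$ to $1-\frac1e$, where $e\gg0$. We obtain $\Gamma'\in\Phi_p$ such that $\lfloor\Gamma'\rfloor=\Supp P$, the divisor $A:=K_W+\Gamma'$ is big, and $A\sim_\Qq P-P'$. Here $P'\ge0$ has no common component with $P$. For $0<\eta\ll1$, the pair $(W,\Gamma'-\eta P+\eta P')$ is klt, and its log canonical divisor is $\Qq$-linearly equivalent to $(1-\eta)A$. By \cite{BCHM10}, $(W,\Gamma')$ therefore has a log canonical model $(Y,\Gamma_Y)$.

The image of $P-P'$ on $Y$ is ample, so some component $E$ of $P$ is not contracted. Adjunction to the normalization of its image $E_Y$ gives
$$v:=(K_Y+\Gamma_Y)^{j-1}\cdot E_Y\ge v_{j-1}.$$
Consider the Newton--Okounkov body of $P$ \cite{LM09} for a flag that starts with $E$ and ends at a general point of $E$. The divisor $P$ itself gives the point $(a_E,0,\dots,0)$. The sections of $k(K_Y+\Gamma_Y)$, multiplied by the equation of $kP'$, are sections of $kP$. Their restrictions to $E$ span a space of dimension asymptotic to $vk^{j-1}/(j-1)!$. So the slice of the body with first coordinate $0$ has volume at least $v/(j-1)!$. By convexity, $\vol(P)\ge a_Ev\ge v_{j-1}/p$.
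\end{proof}

\subsection{Adjunction}
Let $G$ be as in Proposition \ref{prop:degree} and let $F$ be its normalization. The next two lemmas are variants of \cite[Theorem 4.2]{HMX14} and \cite[Theorems 3.11 and 3.12]{Bir19}. We give the arguments because we need to keep track of denominators.

\begin{lem}\label{lem:family}
There are a resolution $W\to F$, a canonical divisor $K_W$, and a $\Qq$-divisor $\Lambda^0$ with the following properties.
\begin{enumerate}
\item $K_W+\Lambda^0=K_X|_W$ as $\Qq$-divisors.
\item The sub-pairs $(W,\Lambda^0)$ and $(W,\Lambda^0+\Delta|_W)$ are klt, and $(W,\Lambda^0+(\Delta+X_0+X_\infty)|_W)$ is lc.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a log resolution $X'\to X$. Let $\partial'$ be the reduced snc divisor consisting of the exceptional locus and the preimage of $\Delta+X_0+X_\infty$. As $G$ contains a very general point, its strict transform is the image of a fiber $W$ under a morphism $g\colon\mathcal W\to X'$ as in Subsection \ref{sub:vg}. We may assume that $g$ is \'etale at the generic point of $W$, and that $\partial:=g^{-1}(\partial')_{\mathrm{red}}$ is relatively snc over $T$.

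Define $\Lambda^0$ by restricting to $W$ the crepant pullback of $(X,0)$ to $\mathcal W$. Dividing the pullback of $\dlog t\wedge\omega$ by a local generator of $\omega_T$ gives a nonzero rational top form on $W$, whose divisor $K_W$ satisfies (1). The logarithmic ramification formula says that $K_{\mathcal W}+\partial-g^*(K_{X'}+\partial')$ is effective, and this divisor does not contain $W$. This gives (2).
\end{proof}

\begin{lem}\label{lem:adj}
There is a $\Qq$-divisor $\sum\theta_EE$ on $F$ such that
$$\Big(K_F+\sum\theta_EE-K_X|_F\Big)\cdot H^{j-1}\le c\deg G,$$
and such that each prime divisor $E\subset F$ satisfies one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\theta_E\ge1$;
\item there is an integer $\ell\geq1$ such that $\theta_E\ge1-\frac1\ell$, and $\ord_E(M|_F)\in\frac1\ell\Zz$ for every Weil divisor $M$ on $X$ whose support does not contain $G$.
\end{enumerate}
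\end{lem}
\begin{proof}
Let $\Theta$ cut out $G$, and lower to $1$ all of its coefficients that exceed $1$. This changes nothing near the generic point of $G$, and we still have $\Theta\cdot H^{j-1}\cdot G\le c\deg G$. Take a dlt modification $f\colon Y\to X$ of $(X,\Theta)$ \cite[Theorem 3.1]{KK10}, and write $K_Y+\Theta_Y=f^*(K_X+\Theta)$. Every exceptional divisor has coefficient at least $1$ in $\Theta_Y$.

The lc place over $G$ is a normal divisor $S\subset Y$, and $h\colon S\to F$ is a contraction by the connectedness theorem. Write $K_S+\Theta_S=(K_Y+\Theta_Y)|_S$. Then $\Theta_S\ge0$, and $(S,\Theta_S)$ is klt over the generic point of $F$. Let $\sum\theta_EE$ be the discriminant of $(S,\Theta_S)\to F$. The moduli part is the pushforward of a nef divisor \cite{Kaw98,Amb04}, which gives the inequality.

Given $E$, choose a prime divisor $Q\subset S$ dominating it. Let $\mu:=\ord_Qh^*E$ and $\beta:=\mult_Q\Theta_S$. By the definition of the discriminant, $\theta_E\ge1-(1-\beta)/\mu$. If $\beta\ge1$, we are in case (a). Otherwise $(Y,\Theta_Y)$ is plt at the generic point of $Q$. Then no exceptional divisor other than $S$ contains $Q$, and $Y$ has a cyclic quotient singularity along $Q$, of some order $r$ with $\beta\ge1-\frac1r$. Near the generic point of $Q$ the divisor $f^*M$ is integral, so $rf^*M$ is Cartier there. Hence (b) holds with $\ell=r\mu$.
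\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
Take $W$ and $\Lambda^0$ from Lemma \ref{lem:family}. After blowing up, we may assume that the supports of $\Lambda^0$ and $(\Delta+X_0+X_\infty)|_W$ together form an snc divisor. Write
$$\Lambda^0=\sum(1-a_E^0)E,\qquad\Lambda:=\Lambda^0+\Lambda_X|_W=\sum(1-a_E)E.$$
Then $a_E^0>0$ and $a_E\le a_E^0$. Moreover $p(K_W+\Lambda)=\Div(t|_W)$, so $p\Lambda$ is integral.

Let $S$ be the sum of the prime divisors on $W$ that map into $X_0\cup X_\infty$ or have $a_E>1$. By Lemma \ref{lem:family}(2), $a_E>0$ for $E\not\subset S$. Define $\Gamma$ and $P$ as in Lemma \ref{lem:form}. Lemma \ref{lem:family}(2) also gives
$$K_W+\Gamma\ \ge\ K_W+\Lambda^0+(\Delta+X_0+X_\infty)|_W\ =\ \pi^*(K_Z+B)|_W.$$
The right side is big because $\pi|_G$ is generically finite. So $\vol(P)\ge v_{j-1}/p$ by Lemma \ref{lem:form}.

Next we bound $P\cdot H^{j-1}$. Only the divisors $E$ that appear on $F$ contribute. Put $n_E:=\theta_E-1+a_E^0$. By Lemmas \ref{lem:family}(1) and \ref{lem:adj},
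$$\sum n_E\,E\cdot H^{j-1}\le c\deg G.$$
We claim that $n_E\ge0$ for all $E$, and that
\begin{equation}\label{eq:aE}
a_E\le2n_E+\tfrac1p\ord_E(X_\infty|_F)\qquad\text{for }E\subset S.
\end{equation}
In case (a) of Lemma \ref{lem:adj} we have $n_E\ge a_E^0$, and both claims are clear. In case (b), taking $M=K_X$ shows that $a_E^0\in\frac1\ell\Zz_{>0}$, so $n_E\ge a_E^0-\frac1\ell\ge0$. If $E$ maps into $X_0\cup X_\infty$, then $\ord_E((X_0+X_\infty)|_F)\ge\frac1\ell$, and hence
$$a_E\le a_E^0-\tfrac1\ell+\tfrac1p\ord_E(X_\infty|_F).$$
If $a_E>1$, then $a_E^0\ge\frac2\ell$, and hence $a_E\le a_E^0\le2(a_E^0-\frac1\ell)$. This proves \eqref{eq:aE}.

Since $\frac1pX_\infty=\delta H$, we get $P\cdot H^{j-1}\le(2c+\delta)\deg G$. On the other hand, the Hodge index inequality and Fujita approximation give $(P\cdot H^{j-1})^j\ge\vol(P)(\deg G)^{j-1}$. Combining the two proves the proposition.
\end{proof}

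\section{The Seshadri constant of the cone}\label{sec:ses}

\subsection{Choice of constants}
Put $\tau_0=\tau_1=1$. For $j\ge1$ define
$$\lambda_j:=\frac{p(2j+1)^2}2,\qquad\tau_{j+1}:=\frac52(j+1)\,p\lambda_j^{j-1}\tau_j^2,\qquad U_{j-1}:=p\lambda_j^j\tau_j,$$
$$c_j:=\frac{(j+1)\tau_j}{\tau_{j+1}}=\frac2{5p\lambda_j^{j-1}\tau_j}.$$
For $0\le j<g$ define
$$c(j,g):=(g-j)\left(\binom gj\frac{\tau_j}{\tau_g}\right)^{1/(g-j)}.$$

\begin{lem}\label{lem:const}
The following hold.
\begin{enumerate}
\item If $1\le i\le j<g$, then $c_g\le c_i/62$ and $c(j,g)\le(2/11)^{g-i-1}c_i$.
\item $c(j,g)\le1$ for all $0\le j<g$.
\item $(\frac52c_i)^i\,\tau_i=\frac1pU_{i-1}^{-(i-1)}$ for $i\ge1$.
\item $26(n+2)U_n\le(16p)^{2^{n+1}}$ for $n\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $l\ge1$ we have $\tau_{l+1}\ge5\tau_l$ and $\lambda_{l+1}\ge\frac{25}2$. Hence $c_{l+1}/c_l\le\tau_l/(\lambda_{l+1}\tau_{l+1})<\frac1{62}$. Let $r:=g-j$. Since $r/(r!)^{1/r}\le2^{(r-1)/2}$,
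$$c(j,g)=r\left(\frac{c_j\cdots c_{g-1}}{r!}\right)^{1/r}\le31^{-(r-1)/2}c_j\le\left(\frac2{11}\right)^{g-i-1}c_i.$$

(2) For $j\ge1$ this follows from (1). For $j=0$ it says that $\tau_g\ge g^g$. This holds for $g\le2$, and then for all $g$ because $\tau_{g+1}\ge10(g+1)\tau_g$ when $g\ge2$.

(3) This is immediate from the definitions.

(4) We have $78U_1=78\cdot\frac{3125}4p^4<(16p)^4$. For $j\ge2$,
$$U_j=\frac52(j+1)\left(\frac{2j+3}{2j+1}\right)^{2j+2}U_{j-1}^2\le\frac52\left(\frac75\right)^6(j+1)U_{j-1}^2\le19(j+1)U_{j-1}^2.$$
As $19(j+2)\le26(j+1)$, this gives $26(j+2)U_j\le(26(j+1)U_{j-1})^2$.
\end{proof}

\subsection{The descending chain of centers}

\begin{prop}\label{prop:ses}
In Set-up \ref{setup}, assume that $v_i\ge U_i^{-i}$ for all $i<n$. Let $D\ge U_n$ be a rational number such that $D\,\varepsilon(K_Z+B)\ge1$, and take $\delta:=\lambda_m/D$. Then $\varepsilon(H)\ge1$.
\end{prop}
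\begin{proof}
We call a subvariety of dimension $j\ge1$ \emph{small} if its degree is less than $\tau_j$, and \emph{large} otherwise. Note that
\begin{equation}\label{eq:delta}
\delta\le\lambda_m/U_n=\tfrac52c_m.
\end{equation}

\noindent\textbf{Step 1}. Let $Y\subset Z$ be a subvariety of dimension $j-1\geq 0$ through a very general point. We show that $\pi^{-1}(Y)$ is large. Since $H=\frac D{p\lambda_m}X_\infty$,
$$\deg\pi^{-1}(Y)=\frac D{p\lambda_m^j}\,\big(D(K_Z+B)\big)^{j-1}\cdot Y\ge\frac{U_n}{p\lambda_m^j}\ge\tau_m\ge\tau_j.$$
In particular, $X$ is large.

\medskip
\noindent\textbf{Step 2}. Suppose that $\varepsilon(H)<\varepsilon_0<1$, and fix a sufficiently small $\eta>0$. For a subvariety $G$, let $j(G)$ be the largest $j<\dim G$ such that a very general point of $G$ lies on a small $j$-dimensional subvariety of $G$. If there is no such $j$, put $j(G):=0$.

We will construct an infinite chain $X=G_0\supsetneq G_1\supsetneq\cdots$, which is absurd. Write $g_l:=\dim G_l$ and $j_l:=j(G_l)$. Each $G_l$ will contain a very general point of $X$ and satisfy:
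\begin{enumerate}[label=(\roman*)]
\item through a very general point $z\in G_l$ there is a curve $V\subset G_l$ with $H\cdot V<\varepsilon_0\mult_zV$; in particular $g_l\ge1$;
\item $j_0\ge j_1\ge\dots\ge j_l$;
\item $G_l$ is cut out at cost $\sum_{k<l}(c(j_k,g_k)+2\eta)$;
\item $G_l$ is large.
\end{enumerate}
These conditions hold for $l=0$. Suppose that $G_l$ has been constructed, and choose a very general point $z\in G_l$. If $j_l>0$, let $F$ be a small $j_l$-dimensional subvariety of $G_l$ through $z$. If $j_l=0$, let $F:=\{z\}$.

By (iv) and Lemma \ref{lem:count}, there is $0\le A\sim_\Qq c'H$, not containing $G_l$, such that $c'\le c(j_l,g_l)+\eta$ and $(G_l,A|_{G_l})$ is not klt at $z$. After scaling $A$ down, we may assume that this pair is also lc at $z$. Let $G_{l+1}$ be an irreducible component through $z$ of its non-klt locus. Then (iii) holds by Lemma \ref{lem:cut}.

The small proper subvarieties of $G_l$ of dimension greater than $j_l$ lie in a countable union of proper closed subsets, and this union misses $z$. This gives (ii). It also shows that $G_{l+1}$ is large if $g_{l+1}>j_l$.

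\medskip
\noindent\textbf{Step 3}. We check (i). Since $z\in G_{l+1}$, a very general point $z'$ of $G_{l+1}$ avoids the subsets of $G_l$ that are excluded in (i) and in Lemma \ref{lem:curve}. Take a curve $V\subset G_l$ through $z'$ as in (i). By Lemma \ref{lem:const}(2),
$$A\cdot V<(1+\eta)\varepsilon_0\mult_{z'}V<\mult_{z'}V.$$
By Lemma \ref{lem:curve}, $V$ lies in the non-klt locus of $(G_l,A|_{G_l})$. Near $z'$ this locus is $G_{l+1}$, so $V\subset G_{l+1}$.

\medskip
\noindent\textbf{Step 4}. We check (iv). Put $i:=g_{l+1}\geq1$. By Steps 1 and 2, we may assume that $\pi|_{G_{l+1}}$ is generically finite and that $i\le j_l$. Then $i\le j_k<g_k$ for all $k\le l$, and the $g_k$ are distinct. By Lemma \ref{lem:const}(1), $G_{l+1}$ is cut out at cost
$$c:=\sum_{s\ge0}\left(\frac2{11}\right)^sc_i+2m\eta=\frac{11}9c_i+2m\eta.$$
By \eqref{eq:delta} and Lemma \ref{lem:const}(1), $\delta\le\frac5{124}c_i$. Since $\frac{22}9+\frac5{124}<\frac52$ and $\eta$ is small, we have $2c+\delta<\frac52c_i$. Now Proposition \ref{prop:degree} and Lemma \ref{lem:const}(3) give
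$$\left(\frac52c_i\right)^i\deg G_{l+1}\ge\frac{v_{i-1}}p\ge\frac1pU_{i-1}^{-(i-1)}=\left(\frac52c_i\right)^i\tau_i.$$
Thus $G_{l+1}$ is large, and the construction continues.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:vol}}
By Lemma \ref{lem:const}(4), it is enough to prove the following.

\begin{thm}\label{thm:U}
Let $(Z,B)$ be as in Theorem \ref{thm:vol}. Then $\vol(K_Z+B)\ge U_n^{-n}$. If $K_Z+B$ is nef, then $\varepsilon(K_Z+B)\ge1/U_n$.
\end{thm}
\begin{proof}
We use induction on $n$, so we may assume that $v_i\ge U_i^{-i}$ for $i<n$.

On a log resolution, take the strict transform of $B$ plus the reduced exceptional divisor, and replace every coefficient $1$ by $1-\frac1e$ with $e\gg0$. The result is a klt pair of general type with coefficients in $\Phi_p$. Let $(Z',B')$ be a $\Qq$-factorial minimal model of it \cite{BCHM10}. On a common resolution, the pullback of $K_Z+B$ exceeds that of $K_{Z'}+B'$ by an effective divisor. Also $\vol(K_{Z'}+B')\ge\varepsilon(K_{Z'}+B')^n$. So we may assume that we are in Set-up \ref{setup}, and we only need to show that $\varepsilon:=\varepsilon(K_Z+B)\ge1/U_n$.

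Suppose not. Put
$$\theta:=1-\frac1{2(2m+1)^2},$$
and choose a rational number $D$ with $1/\varepsilon\le D<1/(\theta\varepsilon)$. Then $D>U_n$, and Proposition \ref{prop:ses} gives $\varepsilon(X_\infty)\ge p\lambda_m/D$. Let
$$k:=\left\lfloor\frac{(m+1)D}{p\lambda_m}+\frac1p\right\rfloor.$$
The divisor
$$kX_\infty-K_X-\Delta-\Big(1+\frac1p\Big)X_0\ \sim_\Qq\ \Big(k+1-\frac1p\Big)X_\infty$$
has Seshadri constant greater than $m+1$. By Lemma \ref{lem:jets}, $H^0(X,kX_\infty)$ separates $1$-jets at a general point. By \eqref{eq:sections}, the log canonical ring of $(Z,B)$ contains $m=n+1$ algebraically independent homogeneous elements whose degrees are multiples of $p$ and are at most $pk$.

By Theorem \ref{thm:jac}, $|\lfloor N(K_Z+B)\rfloor|$ is generically finite for some
$$N\le2p(1+mpk)\le2p(m+1)+\frac{2pm(m+1)}{\lambda_m}D=2p(m+1)+\left(1-\frac1{(2m+1)^2}\right)D.$$
We have $D>U_n\ge5\lambda_m^2\ge8(m+1)\lambda_m=4p(m+1)(2m+1)^2$. Hence $N\le\theta D$, and
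$$\varepsilon\ge\frac1N\ge\frac1{\theta D}>\varepsilon,$$
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap} and Corollary \ref{cor:mld}}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The equality $\delta_{\glct}(d,p)=\delta_{\lct}(d+1,p)$ is \cite[Lemma 3.7]{BL23}, and the upper bound is Example \ref{ex:gap}. We prove the lower bound by induction on $d$. For $d=1$ we have $\delta_{\glct}(1,p)=1/q_1$ by \cite[Proposition 4.3]{BL23}.

Let $d\ge2$. Suppose that $(X,B+(1-\gamma)S)$ is a projective lc pair of dimension $d$ with numerically trivial log canonical divisor, where $B\in\Phi_p$, $S\ne0$ is an effective Weil divisor, and $0<\gamma<(16p)^{-2^d}$. Then $S$ is reduced and has no common component with $B$.

Pass to a dlt model and run a $(K_X+B)$-MMP with scaling. It ends with a Mori fiber space on which $S$ is relatively ample. By induction applied to a general fiber, the base is a point. So we may assume that $X$ is a $\Qq$-factorial klt Fano variety with $\rho(X)=1$. Since $\gamma<\delta_{\glct}(d-1,p)=\delta_{\lct}(d,p)$, the pair $(X,B+S)$ is lc.

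Let $e:=\lfloor1/\gamma\rfloor+1$. Then $0<\gamma-\frac1e<\gamma^2$, and
$$A:=K_X+B+\Big(1-\frac1e\Big)S\equiv\Big(\gamma-\frac1e\Big)S$$
is ample. Lemma \ref{lem:jets} with $M=0$ and $\Delta=0$ shows that $\varepsilon(-K_X)\le d+1$. As $-K_X\equiv B+(1-\gamma)S$, we get $\varepsilon(S)\le2(d+1)$. By Theorem \ref{thm:vol},
$$26(d+2)(16p)^{-2^{d+1}}\le\varepsilon(A)<2(d+1)\gamma^2<2(d+1)(16p)^{-2^{d+1}},$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mld}]
In case (1), \cite[Lemma 3.9]{BL23} says that $\Rct(X,B;S)$ is either $1$ or at most $1-\delta_{\glct}(d,p)$. In case (2), \cite[Proposition 3.12(1)]{BL23} says that $(X,B)$ is $\delta_{\glct}(d,p)$-lc. In case (3), a divisor with log discrepancy $a<1$ appears with coefficient $1-a$ on a crepant model that extracts no other divisor \cite[Corollary 1.4.3]{BCHM10}, so $a\ge\delta_{\glct}(d,p)$. All three claims now follow from Theorem \ref{thm:gap}.
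\end{proof}

\section{Examples}\label{sec:ex}

The following are Koll\'ar's examples \cite{Kol94}, with the initial term of the Sylvester recursion changed to $\bar p$. We use the identities
$$q_l=\bar p\prod_{i<l}(q_i+1),\qquad\sum_{i<l}\frac1{q_i+1}=\frac1{\bar p}-\frac1{q_l}.$$
Below, $L$ and the $L_i$ are hyperplanes in general position.

\begin{ex}\label{ex:gap}
The pair
$$\Big(\mathbb P^d,\ \frac1{\bar p}L+\sum_{i=0}^{d-1}\frac{q_i}{q_i+1}L_i+\Big(1-\frac1{q_d}\Big)L_d\Big)$$
is klt and Calabi--Yau. Hence $\delta_{\glct}(d,p)\le1/q_d$.
\end{ex}

\begin{ex}\label{ex:vol}
On $Z=\mathbb P^n$ take $B:=\frac1{\bar p}L+\sum_{i=0}^n\frac{q_i}{q_i+1}L_i$. Then $K_Z+B$ has degree $1/q_{n+1}$, so its volume is $q_{n+1}^{-n}$.

Put $d_i:=q_{n+1}/(q_i+1)$, which is a multiple of $\bar p$. The divisor $d_i(K_Z+B)$ has degree $1/(q_i+1)$ and is integral away from $L_i$. So its round-down has degree zero and has a nonzero section $\sigma_i$. The powers $\sigma_i^{q_i+1}$ are the equations of the $L_i$ in $|q_{n+1}(K_Z+B)|=|\mathcal O(1)|$. Hence the $\sigma_i$ are algebraically independent. Finally,
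$$\bar p\,(1+d_0+\dots+d_n)=q_{n+1},$$
so equality holds in Theorem \ref{thm:jac}.
\end{ex}

\begin{rem}
By Example \ref{ex:vol}, Theorem \ref{thm:jac} loses nothing on the conjectural extremal pairs. It also proves the bound $\vol(K_Z+B)\ge q_{n+1}^{-n}$ for every pair that has $n+1$ algebraically independent forms, of degrees divisible by $p$, whose total degree is less than $q_{n+1}/\bar p$. The constant $16$ comes from the cutting of centers and from the passage from the Seshadri constant of the cone to actual forms.
\end{rem}

\end{document}
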